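\documentclass[11pt]{article}

\usepackage[margin=2cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{algpseudocode}
\usepackage{hyperref}

\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{observation}{Observation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\Polytime}{\mathrm{P}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\coNP}{\mathrm{coNP}}
\newcommand{\UEOPL}{\mathrm{UEOPL}}
\newcommand{\Arrival}{\mbox{\rm ARRIVAL}}
\newcommand{\PLCP}{\mbox{\rm P-LCP}}
\newcommand{\PSystem}{\mbox{\rm P-SYSTEM}}
\newcommand{\Balance}{\mbox{\sc Balance}}
\newcommand{\eps}{\varepsilon}

\title{From $\Arrival$ to $\PLCP$: Networks of arbitrary monotone gates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
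\maketitle

\begin{abstract}
  Imagine a network whose wires carry real numbers. Integer linear
  combinations of these numbers are fed into monotone gates, and we do not
  know what is inside the gates. The wiring, however, guarantees that the
  network has exactly one equilibrium, whichever gates are plugged in. The
  railway game $\Arrival$ can be written in this form, and so can discounted
  two-player graph games and the P-matrix linear complementarity problem
  ($\PLCP$).

  How hard is it to find the equilibrium?

  For gates with a bounded number of inputs, we prove that the problem is
  polynomial-time equivalent to $\PLCP$. For any number of inputs, we prove
  that polynomially many gate evaluations suffice. The latter holds for every
  map whose Jacobians lie in a known convex set of nonsingular matrices, and
  hence for contractions in any known norm. It follows that the conjectured
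  $\UEOPL$-hardness of $\PLCP$ cannot be shown by a reduction that keeps its
  input inside the gates. We do not settle whether $\PLCP$ is in $\Polytime$.
\end{abstract}

\section{Introduction}
A \emph{gate} of \emph{fan-in} $k$ is a function $g:\R^k\rightarrow\R$ such
that for all $u,v\in\R^k$,
\begin{equation}\label{eq:gate}
\min_j\,(u_j-v_j)\;\leq\; g(u)-g(v)\;\leq\;\max_j\,(u_j-v_j).
\end{equation}
Equivalently, $g$ is monotone, and adding $t$ to all its inputs adds $t$ to its
output. Maxima, minima and averages are gates. So is
$(u_1,u_2)\mapsto u_1-h(u_1-u_2)$, for any nondecreasing $1$-Lipschitz function
$h$. Inequalities between vectors are meant in every coordinate, also the
strict ones, and $\|\cdot\|$ denotes the maximum norm and its operator norm.

A \emph{wiring} consists of matrices $B_1,\ldots,B_n\in\Z^{k\times n}$. A
\emph{representative} is an $n\times n$ matrix whose $i$-th row is one of the
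rows of $B_i$, for all $i$. The wiring is \emph{regular} if all representatives
have positive determinant. A regular wiring and gates $g_1,\ldots,g_n$ form a
\emph{P-system}, and an \emph{equilibrium} is a zero $y\in\R^n$ of the map
\[
F(y)=\bigl(g_1(B_1y),\ldots,g_n(B_ny)\bigr).
\]
We let $\beta$ be the largest absolute value of an entry of the wiring, and we
set $\kappa=n!\,\beta^n$. By $\JJ_B$ we denote the convex set of matrices whose
$i$-th row is a convex combination of the rows of $B_i$, for all $i$. The
following facts are folklore.

\begin{theorem}\label{thm:unique}
  In a P-system, the following statements hold.
  \begin{itemize}
  \item[(i)] Every $J\in\JJ_B$ satisfies $\|J\|\leq\kappa$ and
    $\|J^{-1}\|\leq\kappa$.
  \item[(ii)] For all $y,y'$, there is $J\in\JJ_B$ with $F(y)-F(y')=J(y-y')$.
  \item[(iii)] For every $\Delta\neq 0$, there is $i$ such that the entries of
    $B_i\Delta$ are all at least $\|\Delta\|/\kappa$, or all at most
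    $-\|\Delta\|/\kappa$.
  \item[(iv)] There is exactly one equilibrium $y^*$, and
    $\|y-y^*\|\leq\kappa\|F(y)\|$ for all $y$.
  \end{itemize}
\end{theorem}

\begin{proof}
  The determinant is linear in each row, so $\det J$ is a convex combination of
  positive integers. Hence $\det J\geq1$, and Cramer's rule gives
  $\|J^{-1}\|\leq n!\,\beta^{n-1}$. Together with $\|J\|\leq n\beta$, this is
  (i). Statement (ii) is (\ref{eq:gate}), applied row by row. If (iii) fails,
  then for each $i$, some convex combination of the entries of $B_i\Delta$ has
  absolute value below $\|\Delta\|/\kappa$. This yields $J\in\JJ_B$ with
  $\|J\Delta\|<\|\Delta\|/\kappa$, contradicting (i). By (i) and (ii), $F$ is
  bi-Lipschitz. Its image is therefore closed, and it is open by invariance of
  domain. Thus $F$ is a bijection, and (iv) follows.
\end{proof}

Up to a common sign of the determinants, regularity is also necessary for (iv)
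to hold with all gates. Otherwise, the connected set $\JJ_B$ contains a singular
matrix, and this matrix is the map $F$ for suitable linear gates.

We access a gate only through \emph{evaluations}. Given a rational point $u$
and an accuracy $\delta$, an evaluation returns a rational number within
$\delta$ of $g(u)$.

\begin{definition}
  Given a P-system, an integer $\rho\geq\max\{1,\|F(0)\|\}$ and a rational
  $\eps\in(0,1]$, problem $\PSystem$ is to find $y$ with $\|y-y^*\|\leq\eps$.
  We write $L=\lceil\log_2(2\kappa\rho/\eps)\rceil$.
\end{definition}

The number $L$ is polynomial in the input size. If the coordinates of $y^*$ are
fractions with denominators of polynomial bit length, then a sufficiently small
$\eps$ and continued fractions give $y^*$ exactly. This applies to the
following two examples.

In $\Arrival$~\cite{DGKMW}, a train moves through a directed graph, and each
vertex sends it alternately to its even and to its odd successor. We want to
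know whether the train reaches its destination. Let $x_v$ stand for the number
of visits to $v$, and $e_v$ for the number of departures to the even successor.
Haslebacher~\cite{Has} showed that the answer can be read off a system
\[
x=\lambda\bigl(A_0e+A_1(x-e)\bigr)+b,\qquad e_v=h(x_v)\quad\mbox{for all $v$}.
\]
Here, $A_0$ and $A_1$ are the $0/1$-matrices of the even and odd successors
among the nonterminal vertices, $\lambda<1$ is exponentially close to $1$, and
$h$ interpolates $\lceil t/2\rceil$ linearly between the integers. The equation
$e_v=h(x_v)$ is a gate with inputs $e_v$ and $e_v-x_v$. Eliminating $e$ from a
representative leaves $I-\lambda P$, where $P\geq0$ has column sums at most
$1$. After clearing denominators, we thus have a P-system of fan-in $2$. It
remains one if $h$ is replaced by any other timetable for the switch.

The second example is $\PLCP$. We are given a \emph{P-matrix} $M$ (all principal
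minors are positive) and a vector $q$, both integral, and we want the unique
$z$ with
\begin{equation}\label{eq:lcp}
z\geq 0,\qquad Mz+q\geq 0,\qquad z^T(Mz+q)=0;
\end{equation}
see~\cite{CPS}. This is the P-system $\min\{z_i,(Mz)_i+q_i\}=0$, $i=1,\ldots,n$,
whose representatives have the principal minors of $M$ as their determinants.
Regular wirings with minimum gates of larger fan-in go back to Cottle and
Dantzig~\cite{CD}, and P-matrix equations with monotone scalar nonlinearities
to Sandberg and Willson~\cite{SW}.

Dohrau et al.~\cite{DGKMW} placed $\Arrival$ in $\NP\cap\coNP$ and asked whether
it is easy, or whether some notion of hardness applies to it. It is easy: Fan
and Kim~\cite{FK} gave a polynomial-time algorithm. Polynomial-time algorithms
are now also known for contractions in every fixed $\ell_p$
norm~\cite{DFZ,L1,Lp}, and in the maximum norm~\cite{OpenAI,Fea}, which covers
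the classical two-player graph games. The question has thereby moved on to
$\PLCP$. Simple stochastic games reduce to it~\cite{GR,BFGSSW}, and so does
$\Arrival$, through a gadget for the particular function $h$ above, due to
Haslebacher, Hoang and Skomra~\cite{HHS}. Fearnley, Gordon, Mehta and
Savani~\cite{FGMS} placed $\PLCP$ in the class $\UEOPL$ (Unique End of Potential
Line) and conjectured it to be complete for this class.

We have not been able to prove or refute this conjecture, nor to solve $\PLCP$
in polynomial time. What we determine is how much power can be hidden in the
gates. Section~\ref{sec:lcp} shows that arbitrary gates of bounded fan-in are no
harder than the minimum of two numbers. This extends the reductions
in~\cite{BFGSSW,HHS}, which concern explicit maxima and minima and one specific
switch. Section~\ref{sec:queries} gives a polynomial bound on the number of
evaluations for every fan-in, as a case of a result about convex sets of
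Jacobians. Such bounds were published for contractions in the maximum
norm~\cite{CLY} and in the $\ell_p$ norms~\cite{HLSW}. Section~\ref{sec:hard}
draws the consequence for the conjecture.

\section{$\PSystem$ reduces to $\PLCP$}\label{sec:lcp}
A gate may have exponentially many breakpoints, so we cannot hope to learn it.
Instead, we keep weights on guesses for the input $B_iy^*$ that gate $i$
receives at the equilibrium. In each round, we replace the gate by a simple
stand-in that depends only on these weights, and we solve the resulting
explicit system. An evaluation of the real gate then refutes some guesses,
and we hand their weight to other guesses. The point is that a correct guess
never loses, while in each round, the correct guess for at least one gate wins.

The weight updates follow the pattern of the weighted majority
algorithm~\cite{LW}. Weights on guesses for a constant number of coordinates,
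stored implicitly, also appear in the price search of~\cite{OpenAI}. That search
is free to choose its prices. In our case, the points must be consistent with
the wiring, and this is what we need $\PLCP$ for.

We begin with the explicit systems. A \emph{formula} is a binary tree with
$\max$ or $\min$ at each inner node and a term $u_j-c$ at each leaf, where the
constant $c$ depends on the leaf. Every formula defines a gate. The \emph{shape}
of a formula is the formula without its constants. The next lemma uses the
standard translation of maxima and minima into complementarity
conditions~\cite{GR,BFGSSW}.

\begin{lemma}\label{lem:formula}
  Given a regular wiring and $n$ shapes, we can compute in polynomial time an
  integral P-matrix $M$, with one row per inner node, that has the following
  property. For any integer constants at the leaves, we can compute in
  polynomial time an integral vector $q$, and from the solution of
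  (\ref{eq:lcp}) the equilibrium of the resulting P-system.
\end{lemma}

\begin{proof}
  Let $c$ be the vector of all constants. For an inner node $e$ whose children
  have values $\ell$ (left) and $r$ (right), we introduce a variable $z_e$. At a
  $\max$ node, we set $d_e=\ell-r$ and assign the value $r+z_e$ to $e$. At a
  $\min$ node, we set $d_e=r-\ell$ and assign the value $r-z_e$. A leaf $u_j-c$
  of the $i$-th formula has value $(B_iy)_j-c$. All values and all $d_e$ are then
  integer linear forms in $y,z,c$. The values are the correct ones if and only
  if $z_e=\max\{d_e,0\}$ for all $e$.

  The vector of values at the $n$ roots has the form $Cy+Dz+D'c$, where $C$ is
  the representative selected by the rightmost leaves. It vanishes exactly for
  $y=-C^{-1}(Dz+D'c)$. Substituting this into $d$, we can write
  \[
  \det(C)\,(z-d)=Mz+q,
  \]
  where $M$ is integral and independent of $c$, and $q$ is an integer linear
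  function of $c$. The conditions $z_e=\max\{d_e,0\}$ become (\ref{eq:lcp}).

  A matrix $M$ is a P-matrix if and only if $z=0$ is the only vector with
  $z_e(Mz)_e\leq0$ for all $e$~\cite[Theorem 3.3.4]{CPS}. Take such a vector
  $z$, set $c=0$, and let $y$, $d$ and the values be given by the linear forms
  above. We have $z_e(z_e-d_e)\leq0$, so $z_e$ lies between $0$ and $d_e$. In
  other words, the value of each inner node lies between the values of its
  children. As the roots have value $0$, no vector $B_iy$ is entirely positive
  or entirely negative. Theorem~\ref{thm:unique}(iii) gives $y=0$. Then all nodes
  have value $0$, and hence $z=0$.
\end{proof}

Now we construct the stand-ins. Let $R$ be a positive integer, let $\delta\leq1$
be a power of two, and let $A=\delta\Z^k\cap[-R,R]^k$. For weights
$w:A\rightarrow\R_{\geq0}$, we write $w\{a<u\}$ for the total weight of all
$a\in A$ with $a<u$, and similarly for other conditions.

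\begin{definition}\label{def:standin}
  Let $w$ have total weight $W>0$, and let $m=4kn$. For $j=1,\ldots,k$, we set
  $p_{j,0}=-R-\delta$, and for $r=1,\ldots,m$, we let $p_{j,r}$ be the smallest
  multiple $t$ of $\delta$ with $w\{a_j\leq t\}\geq rW/m$. A \emph{corner} is a
  point $p=(p_{1,r_1},\ldots,p_{k,r_k})$ with $0\leq r_j\leq m$. It is
  \emph{high} if $w\{a\leq p\}\geq w\{a>p\}$. The \emph{stand-in} for $w$ is the
  gate
  \[
  s_w(u)=\max_{p\ \mathrm{high}}\ \min_j\,(u_j-p_j).
  \]
\end{definition}

The corner $(p_{1,m},\ldots,p_{k,m})$ is always high. If we list all $(m+1)^k$
corners and substitute this one for each corner that is not high, we obtain a
formula for $s_w$ whose shape does not depend on $w$.

\begin{lemma}\label{lem:balanced}
  If $s_w(u)=0$, then
  \begin{equation}\label{eq:balanced}
  w\{a>u\}\leq w\{a\leq u\}\qquad\mbox{and}\qquad
  w\{a<u\}\leq w\{a\geq u\}+\frac{W}{2n}.
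  \end{equation}
\end{lemma}

\begin{proof}
  The equation $s_w(u)=0$ says that some high corner $p$ satisfies $p\leq u$, and
  that no high corner satisfies $p<u$. The first fact gives
  \[
  w\{a>u\}\leq w\{a>p\}\leq w\{a\leq p\}\leq w\{a\leq u\}.
  \]
  For the second inequality, we may assume that $u_j>p_{j,0}$ for all $j$, since
  otherwise $w\{a<u\}=0$. Let $p'_j$ be the largest of the numbers $p_{j,r}$ that
  are smaller than $u_j$. The open interval $(p'_j,u_j)$ contains none of these
  numbers, so $w\{p'_j<a_j<u_j\}\leq W/m$ by their definition. As $p'<u$, the
  corner $p'$ is not high. Therefore,
  \[
  w\{a<u\}\leq w\{a\leq p'\}+\frac{kW}{m}
  \leq w\{a>p'\}+\frac{kW}{m}
  \leq w\{a\geq u\}+\frac{2kW}{m},
  \]
  and $2k/m=1/(2n)$.
\end{proof}

For the following procedure, we choose $R=\kappa^2\rho$, and we let $\delta$ be
the largest power of two with $\delta\leq\eps/(16\kappa^3)$. There is one weight
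function $w_i$ on $A$ per gate, and all weights are initially $1$.\medskip

\begin{algorithmic}
\Procedure{Balance}{$B_1,\ldots,B_n,\rho,\eps$}
\Loop
\State{$y:={}$the equilibrium for the stand-ins $s_{w_1},\ldots,s_{w_n}$}
  \Comment{one $\PLCP$}
\State{for all $i$, set $u^i:=B_iy$, and let $\gamma_i$ be within $\delta$ of $g_i(u^i)$}
\If{$|\gamma_i|\leq\eps/(2\kappa)$ for all $i$}
\State{\Return $y$}
\EndIf
\State{for all $i$ with $\gamma_i>2\delta$: set $w_i$ to $0$ on $\{a\geq u^i\}$ and double it on $\{a<u^i\}$}
\State{for all $i$ with $\gamma_i<-2\delta$: set $w_i$ to $0$ on $\{a\leq u^i\}$ and double it on $\{a>u^i\}$}
\EndLoop
\EndProcedure
\end{algorithmic}

\begin{lemma}\label{lem:rounds}
  $\Balance$ returns $y$ with $\|y-y^*\|\leq\eps$, after at most
  $6n\ln|A|+1=O(knL)$ rounds.
\end{lemma}

\begin{proof}
  A returned point satisfies $\|F(y)\|\leq\eps/(2\kappa)+\delta\leq\eps/\kappa$,
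  so it is close enough by Theorem~\ref{thm:unique}(iv). The same statement gives
  $\|y^*\|\leq\kappa\rho$ and thus $\|B_iy^*\|\leq R$. We can therefore fix
  \emph{correct guesses} $a^i\in A$ with $\|a^i-B_iy^*\|\leq\delta$. By
  (\ref{eq:gate}), $|g_i(a^i)|\leq\delta$.

  First we observe that $w_i(a^i)$ never decreases. If $\gamma_i>2\delta$, then
  $g_i(u^i)>\delta\geq g_i(a^i)$, and monotonicity rules out $a^i\geq u^i$. The
  case $\gamma_i<-2\delta$ is symmetric. In particular, the total weight $W_i$ of
  $w_i$ stays positive, and the stand-ins are well-defined.

  Next, consider a round that does not return. Then
  $\|F(y)\|>\eps/(2\kappa)-\delta\geq\eps/(4\kappa)$, and parts (i) and (ii) of
  Theorem~\ref{thm:unique} give $\|y-y^*\|>\eps/(4\kappa^2)$. By part (iii),
  there is $i$ for which all entries of $u^i-B_iy^*$ have the same sign and
  absolute value larger than $\eps/(4\kappa^3)\geq4\delta$. Suppose that they are
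  positive; the other case is symmetric. Then $a^i<u^i$, and (\ref{eq:gate})
  yields $g_i(u^i)>4\delta$, hence $\gamma_i>2\delta$. So $w_i(a^i)$ is doubled
  in this round.

  On the other hand, we have $s_{w_i}(u^i)=0$ for all $i$. By
  (\ref{eq:balanced}), each $W_i$ grows by a factor of at most $1+1/(2n)$ per
  round. After $t$ rounds without return, we get
  \[
  2^t\leq\prod_{i=1}^n w_i(a^i)\leq\prod_{i=1}^n W_i\leq|A|^n\,e^{t/2}.
  \]
  Since $\ln2-1/2>1/6$, this implies $t\leq6n\ln|A|$. Finally,
  $\ln|A|=k\ln(2R/\delta+1)=O(kL)$.
\end{proof}

\begin{theorem}\label{thm:turing}
  For every fixed fan-in $k$, problem $\PSystem$ can be solved in deterministic
  polynomial time, using $O(nL)$ evaluations of each gate and the solutions of
  $O(nL)$ instances of $\PLCP$. All these instances have the same matrix. It has
  order $O(n^{k+1})$ and depends only on the wiring.
\end{theorem}

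\begin{proof}
  It remains to implement a round of $\Balance$. Every update of $w_i$ cuts each
  coordinate axis in one place. After $t$ rounds, $w_i$ is therefore constant on
  each of at most $(t+1)^k$ boxes, with a value that is $0$ or a power of two not
  exceeding $2^t$. We store the boxes and the values. The weight of any box in
  $A$ is then a sum of polynomially many explicit terms. This allows us to find
  the numbers $p_{j,r}$ by binary search, and to decide which corners are high.

  The stand-ins have a fixed shape with $k(m+1)^k-1$ inner nodes each, and their
  constants are multiples of $\delta$. Dividing all constants by $\delta$ divides
  the equilibrium by $\delta$, so Lemma~\ref{lem:formula} applies, with the same
  matrix in every round. The scaled constants have $O(L)$ bits, and hence all
  numbers that occur have polynomial bit length.
\end{proof}

Because the matrix does not change, the adaptive calls can be merged into one.

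\begin{theorem}\label{thm:manyone}
  Let $k\geq2$ be fixed, and suppose that the gates are given by descriptions
  from which they can be evaluated in polynomial time. Then $\PSystem$ reduces to
  a single instance of $\PLCP$ in polynomial time. Conversely, $\PLCP$ reduces to
  $\PSystem$ with minimum gates of fan-in $2$.
\end{theorem}

\begin{proof}
  For the converse, we use the P-system after (\ref{eq:lcp}). The coordinates of
  its equilibrium have denominators at most $\kappa$, so they can be recovered
  from an approximation with $\eps=1/(4\kappa^2)$.

  For the reduction, let $M$ be the matrix of Theorem~\ref{thm:turing}, let $N$ be
  its order, and set $\Lambda=N!\,(\max_{e,f}|M_{ef}|)^N$. If $z$ solves
  (\ref{eq:lcp}) for an integral $q$ and has support $S$, then
  $z_S=-M_{SS}^{-1}q_S$. This has two consequences: the algorithm only needs to be
  told $S$, and every nonzero $z_e$ is at least $1/\Lambda$. We pad the algorithm
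  so that it makes a fixed polynomial number of calls. All its other work,
  including the evaluations, can be done by Boolean circuits of polynomial size
  with AND and NOT gates. These map the supports seen so far to the binary digits
  of the next $q$, and in the end to the output.

  We now list the variables of one large instance, in the order of the
  computation. For each call, there is a block $z$ of $N$ variables, complementary
  to $Mz+q$, where $q$ is written as an affine function of its binary digits. All
  other variables $\zeta$ are complementary to $\zeta-\alpha$, for an affine
  function $\alpha$ of earlier variables, which forces $\zeta=\max\{\alpha,0\}$.
  With $\alpha=1-\Lambda z_e$, the variable $\zeta$ is the bit that indicates
  $z_e=0$. With $\alpha=a+b-1$, it is the AND of the bits $a$ and $b$. The NOT of
  a bit $a$ is the affine function $1-a$.

  The matrix of this instance is block triangular, and each diagonal block is $M$
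  or $(1)$. Its principal minors are products of principal minors of these blocks,
  so it is a P-matrix. By induction along the list of variables, its unique
  solution reproduces the run of the algorithm, including the output.
\end{proof}

\section{Few evaluations suffice}\label{sec:queries}
For large fan-in, $\Balance$ is not efficient. Here we disregard running time and
only count evaluations. It then turns out that gates and wirings are beside the
point, and that the convexity of $\JJ_B$ is all we need.

Throughout this section, $\JJ$ is a nonempty convex set of $n\times n$ matrices
with $\|J\|\leq\kappa$ and $\|J^{-1}\|\leq\kappa$ for all $J\in\JJ$, and $R\geq1$
is an integer.

\begin{definition}
  A map $F:\R^n\rightarrow\R^n$ is \emph{$\JJ$-governed} with zero $y^*$ if
  $\|y^*\|\leq R$, and if for every $x$, there is $J\in\JJ$ with $F(x)=J(x-y^*)$.
\end{definition}

\begin{observation}\label{obs:examples}
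  The following maps are $\JJ$-governed, provided that they have a zero of norm
  at most $R$.
  \begin{itemize}
  \item[(i)] The map $F$ of a P-system of any fan-in, with $\JJ=\JJ_B$.
  \item[(ii)] Every Lipschitz map whose Jacobian lies in $\JJ$ almost everywhere,
    if $\JJ$ is closed.
  \item[(iii)] The map $x\mapsto x-f(x)$, where $f:\R^n\rightarrow\R^n$ is a
    $(1-\gamma)$-contraction in an arbitrary norm $\nu$. Here, $\JJ$ consists of
    the matrices $I-T$ such that $T$ has operator norm at most $1-\gamma$ with
    respect to $\nu$. If $\|x\|/c\leq\nu(x)\leq c\|x\|$ for all $x$, we can take
    $\kappa=2c^2/\gamma$.
  \end{itemize}
\end{observation}

\begin{proof}
  Part (i) is Theorem~\ref{thm:unique}(ii), and part (ii) is the mean value theorem
  for Lipschitz maps~\cite[Proposition 2.6.5]{Cla}. For (iii) and $x\neq y^*$, take
  a linear functional $\psi$ of dual norm $1$ with $\psi(x-y^*)=\nu(x-y^*)$. The map
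  $T\Delta=\psi(\Delta)\,(f(x)-y^*)/\nu(x-y^*)$ has operator norm at most
  $1-\gamma$, and $x-f(x)=(I-T)(x-y^*)$. The bound on $\kappa$ follows from
  $\gamma\,\nu(\Delta)\leq\nu((I-T)\Delta)\leq2\,\nu(\Delta)$.
\end{proof}

As in~\cite{CLY,HLSW}, we maintain a finite set of candidates for $y^*$, and we
evaluate $F$ at a point where every possible answer eliminates many of them. Our
proof that such a point exists follows the use of Brouwer's theorem
in~\cite{HLSW}, with the following cones in place of a norm:
\[
C(\Delta)=\Bigl\{\lambda(J\Delta+e)\;:\;\lambda>0,\ J\in\JJ,\
\|e\|<\frac{\|\Delta\|}{2\kappa}\Bigr\}.
\]
We record three properties. First, $C(\Delta)$ is closed under positive linear
combinations, because $\JJ$ is convex; it is empty for $\Delta=0$. Second,
$0\notin C(\Delta)$, because $\|J\Delta\|\geq\|\Delta\|/\kappa$. Third, for each
$v$, the set of all $\Delta$ with $v\in C(\Delta)$ is open, because the bound on
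$e$ is strict.

\begin{lemma}\label{lem:center}
  Let $Y\subseteq[-R,R]^n$ be finite and nonempty. There is a point $x$ with
  $\|x\|\leq4\kappa^2R$ such that every $v\in\R^n$ lies in $C(x-y)$ for at most
  $\frac{n}{n+1}|Y|$ of the points $y\in Y$.
\end{lemma}

\begin{proof}
  Call $v$ \emph{popular} at $x$ if it lies in $C(x-y)$ for more than
  $\frac{n}{n+1}|Y|$ points $y\in Y$. Let $r=4\kappa^2R$, and suppose for
  contradiction that some vector is popular at each point of the cube
  $Q=[-r,r]^n$. A vector that is popular at $x$ is popular in a neighborhood of
  $x$. A partition of unity thus gives a continuous map $V:Q\rightarrow\R^n$ such
  that $V(x)$ is a convex combination of vectors that are popular at $x$. By
  Carath\'eodory's theorem, $n+1$ of them suffice. Each one misses fewer than
  $|Y|/(n+1)$ of the cones, so there is a cone that contains them all. Hence,
  \begin{equation}\label{eq:incone}
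  \mbox{for every $x\in Q$, there is $y\in Y$ with $V(x)\in C(x-y)$.}
  \end{equation}
  In particular, $V$ has no zero. Fix $J_0\in\JJ$. By Brouwer's theorem, the map
  \[
  x\mapsto-r\,\frac{J_0^{-1}V(x)}{\|J_0^{-1}V(x)\|}
  \]
  has a fixed point $x\in Q$. It satisfies $\|x\|=r$ and $V(x)+\lambda J_0x=0$ for
  some $\lambda>0$. Take $y$ as in (\ref{eq:incone}). We have
  $\|x-y\|\geq3\kappa^2R$, so $\|J_0y\|\leq\kappa R<\|x-y\|/(2\kappa)$. This shows
  that $J_0x=J_0(x-y)+J_0y$ is in $C(x-y)$ as well. But then
  $0=V(x)+\lambda J_0x\in C(x-y)$, which is impossible.
\end{proof}

\begin{theorem}\label{thm:queries}
  Let $\eps\in(0,1]$ and $\ell=\log_2(2\kappa R/\eps)$. There is a deterministic
  strategy, depending only on $\JJ$, $\kappa$, $R$ and $\eps$, that finds for every
  $\JJ$-governed map $F$ a point $x$ with $\|F(x)\|\leq\eps/\kappa$, and thus with
  $\|x-y^*\|\leq\eps$. It makes $O(n^2\ell)$ evaluations of $F$, at points with
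  $O(\ell)$ bits per coordinate and with accuracy $2^{-O(\ell)}$.
\end{theorem}

\begin{proof}
  Let $\delta$ be the largest power of two with $\delta\leq\eps/(18\kappa^4)$, and
  start with $Y=\delta\Z^n\cap[-R,R]^n$. In each step, take $x$ as in
  Lemma~\ref{lem:center}, choose $x'\in\delta\Z^n$ with $\|x'-x\|\leq\delta$, and
  obtain $v$ with $\|v-F(x')\|\leq\delta$. If $\|v\|\leq\eps/(2\kappa)$, then
  $\|F(x')\|\leq\eps/\kappa$, and we return $x'$. Otherwise, we keep only those
  $y\in Y$ for which $v\in C(x-y)$.

  Fix a point $\hat y$ of the initial set with $\|\hat y-y^*\|\leq\delta$. We claim
  that it is never removed. In a step that does not return, write
  $F(x')=J(x'-y^*)$ with $J\in\JJ$. Then $v=J(x-\hat y)+e$, where
  $\|e\|\leq\delta+2\kappa\delta\leq3\kappa\delta$. It follows that
  \[
  \kappa\|x-\hat y\|\geq\|v\|-\|e\|>\frac{\eps}{2\kappa}-3\kappa\delta
  \geq9\kappa^3\delta-3\kappa\delta\geq6\kappa^3\delta.
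  \]
  Hence $\|e\|<\|x-\hat y\|/(2\kappa)$, meaning that $v\in C(x-\hat y)$.

  So $Y$ stays nonempty, while every step except the last multiplies its size by at
  most $n/(n+1)$. The number of steps is therefore at most
  $(n+1)\,n\ln(2R/\delta+1)+1=O(n^2\ell)$.
\end{proof}

By Observation~\ref{obs:examples}, with $R=\kappa\rho$, problem $\PSystem$ can be
solved with $O(n^2L)$ evaluations of each gate, whatever the fan-in. Likewise, the
fixed point of a contraction of $\R^n$ in any known norm can be approximated with
$O(n^2\log(2cR/(\gamma\eps)))$ evaluations.

\section{Is $\PLCP$ $\UEOPL$-hard?}\label{sec:hard}
An instance of the problem that defines $\UEOPL$ describes an exponentially long
line through circuits for successor, predecessor and potential, and the task is to
find the end of the line~\cite{FGMS}. The usual way of proving hardness for such
classes treats the circuits as black boxes. A $\PLCP$ instance has no place for a
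black box, but a P-system does, and Theorem~\ref{thm:manyone} suggests a plan: use
the circuits to define suitable gates, and then compile the gates away. We show
that this plan fails. It fails for gates of unbounded fan-in too, and even if the
reduction is allowed to break our promises.

\begin{definition}
  In the \emph{total version} of $\PSystem$, we are given an arbitrary wiring, a
  rational $\eps\in(0,1]$, and black boxes that return exact rational values
  $g_i(u)$ at rational points $u$. Any of the following is a valid answer:
  \begin{itemize}
  \item[(a)] a point $y$ with $\|F(y)\|\leq\eps$;
  \item[(b)] a representative whose determinant is not positive;
  \item[(c)] an index $i$ and points $u,v$ at which $g_i$ violates (\ref{eq:gate}).
  \end{itemize}
\end{definition}

\begin{lemma}\label{lem:total}
  A valid answer can be found with $O(n^2L)$ evaluations of each $g_i$, where $L$
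  is defined with $\rho=\max\{1,\lceil\|F(0)\|\rceil\}$.
\end{lemma}

\begin{proof}
  If the wiring is not regular, an answer of type (b) needs no evaluation.
  Otherwise, we evaluate $F(0)$ and run the strategy of Theorem~\ref{thm:queries}
  with $\JJ=\JJ_B$ and $R=\kappa\rho$. We stop as soon as two of the evaluations
  form an answer of type (c). As long as this has not happened, let $U_i$ be the
  set of points at which $g_i$ has been evaluated. The function
  \[
  \hat g_i(u)=\min_{v\in U_i}\Bigl(g_i(v)+\max_j\,(u_j-v_j)\Bigr)
  \]
  is a gate, and it agrees with $g_i$ on $U_i$, since (\ref{eq:gate}) holds there.
  Our run is thus a run on the P-system with gates $\hat g_1,\ldots,\hat g_n$. So
  it cannot exceed the bound of Theorem~\ref{thm:queries}. If it returns a point,
  this point has just been evaluated and is an answer of type (a).
\end{proof}

By a \emph{black-box reduction} from $\UEOPL$, we mean a deterministic procedure
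that solves instances with $m$-bit vertices and potentials by creating
polynomially many instances of the total version, possibly adaptively. The
wirings and the numbers $\eps$ have size polynomial in $m$. The procedure accesses
the circuits of its input only by querying them, and it makes polynomially many
queries in total. Each black box $g_i$ may query the circuits as well, and for
each evaluation, the number of its queries and the length of its output are
polynomial in $m$ and in the length of its argument. The procedure must succeed
whichever valid answers it receives. We put no bound on running times.

\begin{theorem}\label{thm:noreduction}
  There is no black-box reduction from $\UEOPL$ to the total version of $\PSystem$.
\end{theorem}

\begin{proof}
  By Lemma~\ref{lem:total}, such a reduction would find the end of the line with
  polynomially many queries to the circuits. The following well-known adversary
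  argument shows that this is impossible.

  Let $T=2^b$. The vertices are the pairs $(t,v)$ with $0\leq t\leq T$ and
  $v\in\{0,1\}^b$, so $m=O(b)$. The line is $(0,v_0),(1,v_1),\ldots,(T,v_T)$, where
  $v_0=0^b$ and the potential is $t$. All other vertices are isolated. The only
  solution is $(T,v_T)$. A query at $(t,v)$ reveals whether $v=v_t$, and if so, the
  neighbors on the line.

  The adversary keeps a fixed initial part $v_0,\ldots,v_s$, starting with $s=0$.
  Queries with $t>s$ are answered with ``isolated'', and queries with $t\leq s$
  according to the fixed part. When $(s,v_s)$ is queried, the adversary first
  chooses $v_{s+1}$ such that $(s+1,v_{s+1})$ has not been queried yet, and
  increases $s$. After fewer than $T-1$ queries, we have $s<T$, and for each $t>s$,
  at least two choices of $v_t$ are consistent with all answers. So $v_T$ is not
  determined.
\end{proof}

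\section{Conclusion}
The train game and the two-player graph games have turned out to be easy. Their
common generalization by gates of bounded fan-in is exactly as hard as $\PLCP$,
however complicated the gates may be. Whether $\PLCP$ is in $\Polytime$ remains
the central question, and our results do not speed up its solution: $\Balance$
applied to a $\PLCP$ only produces further instances of $\PLCP$.

Theorem~\ref{thm:noreduction} is evidence against the hardness conjecture
of~\cite{FGMS}, but not a refutation. It says nothing about reductions that open
up the given circuits and build them into the wiring, in such a way that
regularity depends on what the circuits compute. A hardness proof would have to
be of this kind, or in some other way look inside the circuits. Monotonicity
alone does not make fixed points easy, as Tarski fixed points cannot be found in
polynomial time under cryptographic assumptions~\cite{BFHS}.

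For contractions in the $\ell_p$ norms, polynomial query bounds came first, and
polynomial-time algorithms followed. Theorem~\ref{thm:queries} puts P-systems at
the first of these two stages. A smaller step would be to remove the bound on the
fan-in from Theorem~\ref{thm:turing}. The number of rounds in
Lemma~\ref{lem:rounds} is polynomial in $k$, but our way of storing the weights,
and the size of the stand-ins, are exponential in $k$.

\end{document}
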